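# Abelian p-groups are determined by their modular group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a field of characteristic $p$, and let $G$ be an abelian group whose torsion subgroup is a $p$-group. We prove that the $F$-algebra $FG$ determines $G$ up to isomorphism, and that $G$ is a direct factor of the group of normalized units of $FG$. This settles the isomorphism problem and the direct factor problem for commutative modular group algebras, in ZFC and with no restriction on cardinality, length or torsion-free rank. The proof combines the integral logarithm with a common-complement theorem, one step of which uses elementary submodels, as Kania and Kostana did for discrete subgroups of normed spaces.

## 1. Introduction

Fix a prime $p$. An abelian group is *$p$-mixed* if its torsion subgroup is a $p$-group. This includes all abelian $p$-groups. For a commutative ring $\Lambda$, let $V(\Lambda G)$ be the group of units of $\Lambda G$ of augmentation $1$. A *group basis* is a subgroup of $V(\Lambda G)$ that is a $\Lambda$-basis of $\Lambda G$.

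Let $F$ be a field of characteristic $p$, and let $G$ be an abelian $p$-group or, more generally, a $p$-mixed group. There are two long-standing questions.

* **Isomorphism problem.** Does $FG\cong FH$ imply $G\cong H$?
* **Direct factor problem.** Is $G$ a direct factor of $V(FG)$?

### Previous results

The isomorphism problem was solved for finite abelian $p$-groups by Deskins [5] and for countable ones by Berman [2]. May solved it for totally projective groups of countable length [13], and then for simply presented $p$-groups and $p$-local Warfield groups [14]. Ullery [22] treated $A_n(\mu)$-groups. Göbel and May [7] treated $\aleph_1$-separable groups of cardinality $\aleph_1$ under $\mathrm{MA}+\neg\mathrm{CH}$. Beers, Richman and Walker [1] showed that $\mathbb F_pG$ determines the socle of $G$ with its height filtration.

The latest contributions I know of are May's papers [16, 17], whose texts I have not been able to consult. Margolis's 2022 survey [11, §3], which refers to May's 2014 work, records the problem for general abelian $p$-groups as open.

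For perfect $F$, May [15] proved that $G$ is a direct factor of $V(FG)$ with simply presented complement when $G$ is a $p$-group of cardinality at most $\aleph_1$ and length at most $\omega_1$. Hill and Ullery [9] extended this to direct sums of $p$-groups of cardinality at most $\aleph_1$. See [23] for $A$-groups and [4] for mixed groups under similar cardinality restrictions.

### New results

**Theorem A.** *Let $\Lambda$ be a commutative ring in which $p$ is not a unit, for example a field of characteristic $p$. Let $G$ be a $p$-mixed abelian group and $H$ any group. If $\Lambda G\cong\Lambda H$ as $\Lambda$-algebras, then $G\cong H$. In fact, any two group bases of $\Lambda G$ have a common direct complement in $V(\Lambda G)$.*

**Theorem B.** *For $\Lambda$ and $G$ as in Theorem A, $G$ is a direct factor of $V(\Lambda G)$.*

**Theorem C.** *If $k$ is an algebraically closed field of characteristic $p$ and $G$ is any abelian $p$-group, then $V(kG)/G$ is simply presented.*

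Theorem A also yields a complete classification of commutative group algebras over such a field. Write $G_{p'}$ for the subgroup of elements of finite order prime to $p$.

**Corollary D.** *Let $k$ be algebraically closed of characteristic $p$, and let $G,H$ be arbitrary abelian groups. Then $kG\cong kH$ if and only if $|G_{p'}|=|H_{p'}|$ and $G/G_{p'}\cong H/H_{p'}$.*

For groups without $p$-torsion, Corollary D is due to May [12].

### Method and credit

Kania and Kostana [10] prove that a discrete subgroup $A$ of a normed space is free, a result first obtained by Steprāns [20]. They show by elementarity that discreteness survives division by the trace $A\cap M$ of an elementary submodel $M$. They then assemble a basis along a chain of submodels.

We also use elementary submodels, in one closing-off step. Here a sum of traces is a nice subgroup (Lemma 2.2), and the object we assemble is a common complement of two subgroups (Theorem 3.1). Submodels suit this purpose because a single submodel is adapted to both subgroups at once. Since Lemma 2.2 allows arbitrary families of submodels, singular compactness is not needed.

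Lemma 2.2 is a form of Hill's third axiom of countability, and the extension step in §3 is modelled on the classical proofs of Ulm's theorem. The use of cancellation and joint complements in this subject goes back to Göbel and May [6, 7] and May [16], and I claim no priority for Theorem 3.1 as an abstract statement.

Two further steps remove all restrictions on $G$. The first is an explicit computation of $V(kG)/G$ over an algebraically closed field (§§4–5). It uses the integral logarithm of Oliver and Taylor [18, 21] and an explicit case of Cartier's criterion for logarithmic derivatives. The second is a limit construction for mixed groups (§6).

## 2. Heights, trees and elementary submodels

All groups from now on are abelian. In §§2–3 they are written additively. The same notation will later be used for multiplicative groups.

Put $A_0=A$ and $A_{\alpha+1}=pA_\alpha$, take intersections at limit ordinals, and let $A_\infty=\bigcap_\alpha A_\alpha$. Then $pA_\infty=A_\infty$. A *level* is an ordinal or $\infty$. The *height* of $a\in A$ is the largest level $\alpha$ with $a\in A_\alpha$. Homomorphisms do not decrease heights. The torsion subgroup $tA$ satisfies $(tA)_\alpha=tA\cap A_\alpha$.

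Put $A_{\alpha+}=A_{\alpha+1}$ for ordinals $\alpha$, and $A_{\infty+}=0$. The *Ulm space* $U_\alpha(A)$ is the image of $A_\alpha[p]$ in $A_\alpha/A_{\alpha+}$. This construction is functorial and respects direct sums.

A subgroup $N$ of a $p$-group is *nice* if every coset of $N$ contains an element of maximal height. A finite extension of a nice subgroup $N$ is nice, because its cosets are finite unions of cosets of $N$.

A *tree* is a set $X$ with a base point $0$ and a map $\pi:X\to X$ such that $\pi0=0$ and every element is sent to $0$ by some power of $\pi$. A subtree is a $\pi$-stable subset containing $0$. The *tree group* $\langle X\rangle$ has generators $x\in X$, with the base point set equal to zero, and relations $px=\pi x$.

Tree groups are simply presented $p$-groups, and a direct sum of tree groups is a tree group. Define subtrees $X_\alpha$ by $X_0=X$, $X_{\alpha+1}=\pi X_\alpha$, and intersections at limits and at $\infty$. The following facts are standard [3].

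**Lemma 2.1.** *Every element of $\langle X\rangle$ is uniquely a finite sum $\sum_{x\ne0}n_xx$ with $0\le n_x<p$. For a subtree $Y$, the group $\langle Y\rangle$ embeds as the subgroup of elements supported on $Y$, and this subgroup is nice. Moreover, $\langle X\rangle_\alpha=\langle X_\alpha\rangle$.*

*Proof.* Every element is a nonnegative combination of generators. Repeatedly replacing $px$ by $\pi x$ gives the stated form. If $X$ has $m<\infty$ nonzero elements, the relation matrix is triangular with determinant $p^m$, so the form is unique by counting. The general case follows because $X$ is a directed union of finite subtrees.

This gives the description of $\langle Y\rangle$, and shows that $Y\mapsto\langle Y\rangle$ preserves intersections. Since $p\langle Y\rangle=\langle\pi Y\rangle$, induction gives $\langle X\rangle_\alpha=\langle X_\alpha\rangle$.

Finally, let $z'$ be the part of $z$ supported outside $Y$. If $z+\langle Y\rangle$ meets $\langle X\rangle_\alpha$, then $z$ is supported on $Y\cup X_\alpha$, so $z'\in\langle X\rangle_\alpha$. Thus $z'$ has maximal height in $z+\langle Y\rangle$. ∎

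Let $\theta$ be a regular cardinal so large that all objects under discussion belong to $\mathrm H(\theta)$, the set of sets of hereditary cardinality less than $\theta$.

**Lemma 2.2.** *Let $\varepsilon$ be a projection of a tree group $\langle X\rangle$ onto a direct summand $C$. Let $\mathcal M$ be any set of elementary submodels of $\mathrm H(\theta)$, each having the tree $X$, the group $\langle X\rangle$ and $\varepsilon$ as elements. Then*
$$C(\mathcal M)=\sum_{M\in\mathcal M}(C\cap M)$$
*is nice in $C$.*

*Proof.* If $z\in\langle X\rangle\cap M$, its support belongs to $M$ by elementarity. Being finite, the support is a subset of $M$. Hence $\langle X\rangle\cap M=\langle X\cap M\rangle$.

It follows that $N=\sum_M(\langle X\rangle\cap M)$ is generated by a subtree, so it is nice. Each $M$ is closed under $\varepsilon$, so $\varepsilon N=C(\mathcal M)\subseteq N$. Given $c\in C$, choose $z\in c+N$ of maximal height. Then $\varepsilon z$ lies in $c+C(\mathcal M)$ and has at least the height of $z$. It therefore has maximal height in that coset. ∎

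## 3. Common complements

**Theorem 3.1.** *Let $A^1,A^2$ be direct summands of a $p$-group $E$. Suppose that:*

1. *each $E/A^j$ is isomorphic to a direct summand $C^j$ of a tree group;*
2. *for each level $\alpha$, the subspaces $U_\alpha(A^1)$ and $U_\alpha(A^2)$ have a common complement $Z_\alpha$ in $U_\alpha(E)$.*

*Then $E=A^1\oplus D=A^2\oplus D$ for some subgroup $D$.*

*Proof.* Let $q_j:E\to C^j$ be a split surjection with kernel $A^j$. For $d\in E_\alpha$, write $[d]_\alpha$ for its class in $E_\alpha/E_{\alpha+}$. Call a subgroup $D\le E$ *admissible* if, for all levels $\alpha$ and all $d\in D\cap E_\alpha$,
$$[d]_\alpha\in U_\alpha(E)\quad\Longrightarrow\quad[d]_\alpha\in Z_\alpha .$$
It is enough to check this when $\alpha$ is the height of $d$. The zero subgroup is admissible, and so is the union of a chain of admissible subgroups.

In Steps 1 and 2, $(A,C,q)$ denotes either triple $(A^j,C^j,q_j)$.

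**Step 1.** *If $D$ is admissible, then $q$ is injective on $D$ and preserves the heights of its elements, computed in $E$ and $C$.*

Otherwise there is a nonzero $d\in D$, of height $\alpha$ say, with $qd\in C_{\alpha+}$. Choose such a $d$ of least order.

Suppose $\alpha$ is an ordinal. Then $q(pd)\in C_{\alpha+2}$, so minimality forces $pd\in E_{\alpha+2}$. Write $pd=pe$ with $e\in E_{\alpha+1}$. Then $[d]_\alpha=[d-e]_\alpha\in U_\alpha(E)$. If $\alpha=\infty$, minimality forces $pd=0$, and again $[d]_\alpha\in U_\alpha(E)$.

So $[d]_\alpha$ lies in $Z_\alpha$. It also lies in the kernel of $U_\alpha(E)\to U_\alpha(C)$, which is $U_\alpha(A)$. Hence $[d]_\alpha=0$, a contradiction.

**Step 2.** *If $D$ is admissible, $qD$ is nice and $x\in C$, then some admissible finite extension $D'$ of $D$ satisfies $x\in qD'$.*

Finite extensions of nice subgroups are nice. By induction on the order of $x$ modulo $qD$, we may therefore assume that $x\notin qD$ and $px\in qD$. We may also assume that $x$ has maximal height $\alpha$ in $x+qD$.

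Write $px=qd$ with $d\in D$. By Step 1, $d\in pE_\alpha$. Identifying $E$ with $A\oplus C$, we have $d=(pa,px)$ for some $a\in A_\alpha$. Thus $v=(a,x)$ satisfies
$$v\in E_\alpha,\qquad pv=d,\qquad qv=x .$$
These properties persist if we change $v$ by an element of $A_\alpha[p]$.

If there is a $d_0\in D\cap E_\alpha$ with $[v+d_0]_\alpha\in U_\alpha(E)=U_\alpha(A)\oplus Z_\alpha$, fix one and change $v$ so that $[v+d_0]_\alpha\in Z_\alpha$. Otherwise leave $v$ unchanged. Put $D'=D+\mathbb Zv$.

Every element of $D'\setminus D$ is a multiple, by an integer prime to $p$, of some $v+d'$ with $d'\in D$. So it suffices to check admissibility for $v+d'$. Its height $\beta$ is at most that of $x+qd'$, so $\beta\le\alpha$.

* If $\beta<\alpha$, then $d'\in E_\beta$ and $[v+d']_\beta=[d']_\beta$. The condition holds because $D$ is admissible.
* If $\beta=\alpha$ and $[v+d']_\alpha\in U_\alpha(E)$, then $d'\in E_\alpha$, so an element $d_0$ was fixed above. The class $[d'-d_0]_\alpha$ lies in $U_\alpha(E)$, hence in $Z_\alpha$. Therefore $[v+d']_\alpha\in Z_\alpha$.

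**Step 3.** Consider countable models $M\prec\mathrm H(\theta)$ that have the following as elements: $E$, both maps $q_j$, the set of admissible subgroups, and the data of Lemma 2.2 for both $C^j$. Consider pairs $(\mathcal M,D)$ in which $\mathcal M$ is a set of such models, $D$ is admissible, and
$$q_jD=C^j(\mathcal M)\qquad(j=1,2).$$
The pair $(\emptyset,0)$ qualifies, and these pairs are closed under unions of chains. Take a maximal pair $(\mathcal M,D)$. By Lemma 2.2, both $q_jD$ are nice.

Let $e\in E$. Choose a countable model $M$ as above with $D,e\in M$. Enumerate as $(j_n,x_n)_{n<\omega}$ all pairs $(j,x)$ with $x\in C^j\cap M$. We construct admissible finite extensions
$$D=D^0\le D^1\le\cdots$$
of $D$ such that $D^n\in M$, $D^n\le D+(E\cap M)$ and $x_n\in q_{j_n}D^{n+1}$.

Given $D^n$, the subgroup $q_{j_n}D^n$ is nice. By Step 2 there is a finite set $\Delta\subseteq E$ such that $D^n$ and $\Delta$ generate an admissible subgroup whose image contains $x_n$. By elementarity we may take $\Delta\in M$, and then $\Delta\subseteq M$. Let $D^{n+1}$ be that subgroup.

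The union $D'=\bigcup_nD^n$ is admissible, and $q_jD'=q_jD+(C^j\cap M)$ for both $j$. By maximality, $(\mathcal M\cup\{M\},D')=(\mathcal M,D)$. In particular $q_je\in q_jD$.

As $e$ was arbitrary, both $q_j$ are surjective on $D$. They are injective on $D$ by Step 1. ∎

To verify hypothesis 2 we will use the following remark. Subspaces $Y^1,Y^2$ of a vector space have a common complement if
$$\dim Y^1/(Y^1\cap Y^2)=\dim Y^2/(Y^1\cap Y^2).\tag{3.1}$$
Indeed, choose complements of $Y^1\cap Y^2$ in $Y^1$ and in $Y^2$. Take the graph of an isomorphism between them, and add a complement of $Y^1+Y^2$.

## 4. The logarithm

From now on, $k$ is an algebraically closed field of characteristic $p$. Let $W$ be its ring of Witt vectors and $\sigma$ the Frobenius automorphism of $W$. Groups inside group algebras are written multiplicatively. For $B\le G$ we have $V(kG)\cap kB=V(kB)$, as one sees by applying the $kB$-linear projection $kG\to kB$.

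Define a ring endomorphism $\Phi$ of $WG$ by
$$\Phi\Big(\sum w_gg\Big)=\sum\sigma(w_g)g^p .$$
It reduces to $x\mapsto x^p$ on $kG$.

A *pair* $(G,L)$ is a group $G$ with a subgroup $L$ such that $G/L$ is a $p$-group. A morphism $(G,L)\to(G',L')$ is a homomorphism $G\to G'$ taking $L$ into $L'$. Define a functor from pairs to additive groups by
$$T(G,L)=WG\big/\big(WL+(p-\Phi)WG\big).$$
Write $w[g]$ for the class of $wg$. For a $p$-group $G$, put $T(G)=T(G,1)$. The definition gives
$$T(G,L)/pT(G,L)=kG/(kL+kG^p).\tag{4.1}$$

Fix elements $(w_i)_{i\in J}$ of $W$ lifting an $\mathbb F_p$-basis of $k$. Let $\nu(g)$ be the least $n\ge0$ with $g^{p^n}\in L$, and put
$$x_{g,i}=\sigma^{-\nu(g)}(w_i)[g].$$

**Lemma 4.1.** *The group $T(G,L)$ is the tree group with generators $x_{g,i}$ and relations*
$$px_{g,i}=x_{g^p,i}\quad(g\in G),\qquad x_{g,i}=0\quad(g\in L).$$
*For $B\le G$, the map $T(B,B\cap L)\to T(G,L)$ is injective, and*
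$$T(G,L)_\alpha=T(G_\alpha,G_\alpha\cap L).$$
*If $G$ is a $p$-group, then $T(G,L)=T(G)/T(L)$.*

*Proof.* Let $T^0$ be the tree group with generators $x_g$ and relations $px_g=x_{g^p}$, and $x_g=0$ for $g\in L$. Comparing presentations shows that $w\otimes x_g\mapsto\sigma^{-\nu(g)}(w)[g]$ is an isomorphism $W\otimes_{\mathbb Z}T^0\to T(G,L)$.

The map $\mathbb Z^{(J)}\to W$ given by the $w_i$ is an isomorphism modulo every $p^n$. It therefore becomes an isomorphism after tensoring with the $p$-group $T^0$. This proves the first assertion.

The generators with $g\in B$ form a subtree. By induction, the $\alpha$-th subtree consists of $0$ and the generators with $g\in G_\alpha\setminus L$. Lemma 2.1 now gives the next two assertions. The last is immediate from the definition. ∎

Each homomorphism $\chi:G\to(\mathbb F_p,+)$ defines a $k$-linear derivation $\partial_\chi$ of $kG$ by $\partial_\chi g=\chi(g)g$.

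**Lemma 4.2.** *There is a homomorphism $\gamma:(kG)^\times\to T(G,L)$, natural in the pair and trivial on $k^\times G$, with the following property. For every unit $u$, the class of $\gamma(u)$ in (4.1) has a representative $z\in kG$ such that, for every $\chi$,*
$$\partial_\chi z=y-y^p,\qquad\text{where } y=u^{-1}\partial_\chi u.\tag{4.2}$$

*Proof.* It suffices to give a natural construction for finitely generated $G$ and pass to directed unions.

Let $\mathcal A$ be the $p$-adic completion of $WG$. It has no $p$-torsion, and $\mathcal A/p\mathcal A=kG$. Since $G/L$ is finite, $T(G,L)$ is killed by a power of $p$. Hence the quotient map $WG\to T(G,L)$ extends to $\mathcal A$, and the extension kills $(p-\Phi)\mathcal A$.

Any lift $\tilde u\in\mathcal A$ of $u$ is a unit, and $\tilde u^p/\Phi(\tilde u)=1+px$ for some $x\in\mathcal A$. Put
$$\Gamma(\tilde u)=\frac1p\log\frac{\tilde u^p}{\Phi(\tilde u)}=\sum_{n\ge1}(-1)^{n-1}\frac{p^{n-1}}{n}x^n\in\mathcal A .$$
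The map $\log:1+p\mathcal A\to p\mathcal A$ is a homomorphism, also for $p=2$. So $\Gamma$ is a homomorphism.

If $v\in1+p\mathcal A$ and $\log v=pb$, then $\Gamma(v)=(p-\Phi)b$. Thus the image $\gamma(u)$ of $\Gamma(\tilde u)$ in $T(G,L)$ does not depend on the lift. Naturality is clear. Elements of $G$ and Teichmüller lifts of scalars satisfy $\Phi(\tilde u)=\tilde u^p$, so $\gamma$ kills $k^\times G$.

Let $z$ and $\bar x$ be the reductions of $\Gamma(\tilde u)$ and $x$ modulo $p$. Then $z=\bar x$ for odd $p$, and $z=\bar x-\bar x^2$ for $p=2$. In both cases $\partial_\chi z=\partial_\chi\bar x$.

Choose the lift to be a finite sum $\tilde u=\sum a_ig_i$, and put $f=\sum a_iX_i\in W[X_1,\dots,X_m]$. On this polynomial ring, let $\Phi$ act by $\sigma$ on $W$ and by $X_i\mapsto X_i^p$. Let $\delta$ be the $W$-derivation with $\delta X_i=c_iX_i$, where $c_i\in\mathbb Z$ lifts $\chi(g_i)$. Then $\delta\Phi=p\Phi\delta$, so
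$$\delta\Big(\frac{f^p-\Phi f}{p}\Big)=f^{p-1}\delta f-\Phi(\delta f).$$
Map this identity to $kG$ by $X_i\mapsto g_i$. The element $(f^p-\Phi f)/p$ maps to $u^p\bar x$, and we obtain
$$u^p\,\partial_\chi\bar x=u^{p-1}\partial_\chi u-(\partial_\chi u)^p .$$
Dividing by $u^p$ gives (4.2). ∎

**Lemma 4.3.** *Let $(G,L)$ be a pair with $L$ torsion-free, and let $u\in V(kG)$.*

1. *If $\gamma(u)\in pT(G,L)$, then $u\in G\cdot V(kG^p)$.*
2. *If $\gamma(u)=0$, then $u\in G$.*

*Proof.* (1) Fix $\chi$, and take $z,y$ as in (4.2). By hypothesis $z\in kL+kG^p$. Hence $b=y-y^p=\partial_\chi z$ is supported on $L\setminus G^p$. For large $m$ we have $y^{p^m}\in kL$, so
$$y=b+b^p+\dots+b^{p^{m-1}}+y^{p^m}\in kL .$$

Suppose that $y\notin k$. Since $L$ is torsion-free and $y$ has finite support, there is an $\ell\ne1$ in the support of $y$ with $\ell^p$ outside it. Then $\ell^p$ lies in the support of $y-y^p=b$, a contradiction.

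So $y\in k$, and the equation $\partial_\chi u=yu$ says that $\chi$ is constant on the support of $u$. This holds for every $\chi$, so the support lies in a single coset of $G^p$.

(2) Choose a finitely generated $B\le G$ with $u\in V(kB)$. Apply (1) successively to $B,B^p,B^{p^2},\dots$, using the injectivity in Lemma 4.1. For every $n$, the support of $u$ lies in one coset of $B^{p^n}$.

The torsion subgroup of $B$ embeds in $G/L$, so it is a $p$-group. Therefore $\bigcap_nB^{p^n}=1$, and the support of $u$ is a single point. ∎

## 5. The unit group of a p-group

The next theorem, together with Lemma 4.1, proves Theorem C.

**Theorem 5.1.** *For every $p$-group $G$, the sequence*
$$1\to G\to V(kG)\xrightarrow{\ \gamma\ }T(G)\to0$$
*is exact. It has a splitting $s_G:T(G)\to V(kG)$ that is natural for injective homomorphisms of $p$-groups.*

*Proof.* The kernel of $\gamma$ is $G$ by Lemmas 4.2 and 4.3.

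*Surjectivity.* We may assume that $G$ is finite. Then $T(G)$ is killed by a power of $p$, so it suffices to prove surjectivity onto $T(G)/pT(G)=kG/kG^p$. This group is generated by the elements $ag$ with $a\in k^\times$ and $g\notin G^p$. By naturality we may assume that $G$ is cyclic, generated by $g\ne1$.

Let $\partial=\partial_\chi$ with $\chi(g)=1$. Its kernel is $kG^p$. Choose $y_0\in k$ with $y_0-y_0^p=a$, using that $k$ is algebraically closed. The element $b=a(g-1)$ is nilpotent, so
$$y=y_0+b+b^p+b^{p^2}+\cdots$$
is a finite sum, and $y-y^p=ag$. By (4.2), it suffices to find a unit $u$ with $\partial u=yu$. Such a unit can then be normalized by a scalar.

Put $c=y^p\in kG^p$. Then $y=c+ag$, and
$$-c\prod_{j=1}^{p-1}(j-c)=c-c^p=a^pg^p .$$
So each $j-c$ is a unit of $kG^p$. Define
$$u=\sum_{i=0}^{p-1}u_ig^i,\qquad u_i=a^i\prod_{j=1}^{i}(j-c)^{-1}\in kG^p .$$
We have $u_0=1$, $(i-c)u_i=au_{i-1}$ for $1\le i<p$, and $ag^pu_{p-1}=-c$. These equations give $\partial u=(c+ag)u=yu$.

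The ideal generated by $u$ is therefore $\partial$-stable. It contains $u-\partial^{p-1}u=u_0=1$, so $u$ is a unit.

*The splitting.* In the Prüfer $p$-group choose elements $z_n$ of order $p^n$ with $z_{n+1}^p=z_n$. For each $i\in J$ we construct $v_{n,i}\in V(k\langle z_n\rangle)$ such that
$$v_{0,i}=1,\qquad v_{n+1,i}^p=v_{n,i},\qquad\gamma(v_{n,i})=x_{z_n,i}.$$
Given $v_{n,i}$, choose $v\in V(k\langle z_{n+1}\rangle)$ with $\gamma(v)=x_{z_{n+1},i}$. Then $v^pv_{n,i}^{-1}$ lies in $V(k\langle z_n\rangle)$ and is killed by $\gamma$, so it lies in $\langle z_n\rangle$. Multiplying $v$ by a suitable power of $z_{n+1}$ gives $v_{n+1,i}$.

For $g\in G$ of order $p^n$, let $s_G(x_{g,i})$ be the image of $v_{n,i}$ under $z_n\mapsto g$. This respects the relations of Lemma 4.1 and defines a section of $\gamma$. Injective homomorphisms preserve orders, so the section is natural for them. ∎

We obtain a retraction
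$$r_G:V(kG)\to G,\qquad r_G(u)=u\cdot s_G(\gamma u)^{-1}.$$
For every $B\le G$, it restricts to $r_B$ on $V(kB)$.

## 6. Comparing two group bases

Let $G$ be $p$-mixed. Put $R=kG$ and $V=V(kG)$, and let $I$ be the augmentation ideal.

The group $G/tG$ is orderable, so $k[G/tG]$ is a domain with only trivial units. The kernel of $R\to k[G/tG]$ is generated by nilpotent elements, so it is the nilradical $\mathfrak n$. Consequently $S=1+\mathfrak n$ is a $p$-group, and
$$S=tV,\qquad V=GS,\qquad G\cap S=tG.\tag{6.1}$$

Let $H\le V$ be another group basis. Then $H$ is $p$-mixed and defines the same augmentation. So (6.1) holds for $H$ too.

Define subrings $R_\alpha$ by $R_0=R$, $R_{\alpha+1}=\{x^p:x\in R_\alpha\}$, and intersections at limits and at $\infty$. Put $R_{\alpha+}=R_{\alpha+1}$ for ordinals $\alpha$, and $R_{\infty+}=k$. Induction gives
$$R_\alpha=kG_\alpha=kH_\alpha,\qquad S_\alpha=S\cap R_\alpha .\tag{6.2}$$
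For the second formula, note that $x^p\in S$ implies $x\in S$.

Let $L$ be a maximal torsion-free subgroup of $G\cap H$. By maximality, $(G\cap H)/L$ is torsion. It has no element of prime order $q\ne p$, because an extension of $L$ of index $q$ inside a $p$-mixed group is torsion-free. Also $G/(G\cap H)$ embeds in the $p$-group $V/H$, and symmetrically for $H$. Thus $(G,L)$ and $(H,L)$ are pairs.

Write $C_G=T(G,L)$ and $C_H=T(H,L)$. These are tree groups, and Lemma 4.2 gives homomorphisms
$$\gamma_G:V\to C_G,\qquad\gamma_H:V\to C_H .$$

**Proposition 6.1.** *There are retractions $\rho_G:S\to tG$ and $\rho_H:S\to tH$, and homomorphisms $\beta_G:C_H\to tG$ and $\beta_H:C_G\to tH$, such that for all $u\in S$,*
$$\rho_G(u)=\rho_G(\rho_Hu)\cdot\beta_G(\gamma_Hu),\qquad\rho_H(u)=\rho_H(\rho_Gu)\cdot\beta_H(\gamma_Gu).\tag{6.3}$$

For $p$-groups this is immediate. There $L=1$, and we take $\rho_G=r_G$, $\rho_H=r_H$, $\beta_G=r_Gs_H$ and $\beta_H=r_Hs_G$. The general case is a limit of this one.

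*Proof.* For $n<\omega$, let $R(n)$ be the quotient of $R$ by the ideal generated by all $\ell^{p^n}-1$ with $\ell\in L$. Write $u(n)$ and $B(n)$ for the images in $R(n)$ of a unit $u$ and a subgroup $B$. Then $G(n)=G/L^{p^n}$ and $H(n)=H/L^{p^n}$ are $p$-groups. Both are group bases of $R(n)$, and both contain $L(n)$. Put
$$r_n=r_{G(n)},\qquad r_n'=r_{H(n)},\qquad s_n'=s_{H(n)}.$$

By naturality, $r_ns_n'$ restricts on $T(L(n))$ to $r_{L(n)}s_{L(n)}$, which is trivial. So $r_ns'_n$ factors through $T(H(n),L(n))$. Composing with $C_H\to T(H(n),L(n))$ gives a homomorphism $b_n:C_H\to G(n)$.

For $u\in S$, apply $r_n$ to the decomposition $u(n)=r_n'(u(n))\,s_n'(\gamma(u(n)))$ taken with respect to $H(n)$. Naturality of $\gamma$ yields
$$r_n(u(n))=r_n\big(r_n'(u(n))\big)\cdot b_n(\gamma_Hu).\tag{6.4}$$

We now define a limit operation. The group $G(n)$ contains $tG\times L(n)$. Call a sequence $(g_n)\in\prod_nG(n)$ *tame* if there is a finite subgroup $P\le tG$ with $g_n\in P\times L(n)$ for all large $n$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. Taking the $\mathcal U$-limit of the $P$-components defines a homomorphism $\lim$ from the group of tame sequences to $tG$.

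*Claim.* If $B\le G$ is finitely generated, $m$ is fixed, and $g_n\in B(n)$ and $g_n^{p^m}=1$ for all $n$, then $(g_n)$ is tame.

To see this, let $n\ge m$ and lift $g_n$ to $b\in B$. Then $b^{p^m}=\ell^{p^n}$ for some $\ell\in L$, so $b\ell^{-p^{n-m}}\in tG\cap BL$. The group $P=tG\cap BL$ embeds in the finite group $BL/L$. This proves the claim.

Let $u\in S$. It has $p$-power order and lies in $kB$ for some finitely generated $B\le G$. By naturality $r_n(u(n))\in B(n)$, so this sequence is tame.

Let $x\in C_H$. It has $p$-power order and lies in $T(B',B'\cap L)$ for some finitely generated $B'\le H$. Choose a finitely generated $B\le G$ with $kB'\subseteq kB$. Then
$$s_n'\big(T(B'(n))\big)\subseteq V(kB'(n))\subseteq V(kB(n)).$$
Hence $b_n(x)\in B(n)$, and this sequence is tame too.

We may therefore define homomorphisms
$$\rho_G(u)=\lim r_n(u(n)),\qquad\beta_G(x)=\lim b_n(x).$$
Clearly $\rho_G$ is the identity on $tG$. Define $\rho_H$ and $\beta_H$ symmetrically, with the same ultrafilter.

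Let $u\in S$ and $h=\rho_H(u)$. For $\mathcal U$-almost all $n$ we have $r_n'(u(n))=h(n)\ell_n$ with $\ell_n\in L(n)$. For these $n$, (6.4) reads
$$r_n(u(n))=r_n(h(n))\,\ell_n\,b_n(\gamma_Hu).$$
Taking limits gives the first identity in (6.3). The second follows by symmetry. ∎

## 7. Proof of Theorems A and B

Keep the notation of §6. Put
$$E=tH\oplus C_H,\qquad\iota=(\rho_H,\gamma_H):S\to E,\qquad A^1=\iota(tG),\qquad A^2=\iota(tH).$$
We write $E$ additively. Note that $A^2=tH\oplus0$. The map $\iota$ is injective: by Lemma 4.3(2), the kernel of $\gamma_H$ on $S$ is $tH$, and there $\rho_H$ is the identity.

We verify the hypotheses of Theorem 3.1.

**Lemma 7.1.** *Each $A^j$ is a direct summand of $E$, and each $E/A^j$ is isomorphic to a direct summand of a tree group.*

*Proof.* This is clear for $A^2$. Define $\lambda:E\to tG$ by $\lambda(h,c)=\rho_G(h)\beta_G(c)$. By (6.3), $\lambda\iota=\rho_G$, which is the identity on $tG$. Thus $A^1$ is a summand.

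Let $q:E\to E/A^1$ be the quotient map. The second identity of (6.3), applied to $h\in tH$, gives
$$(h,c)-\iota(\rho_Gh)=\big(\beta_H\gamma_Gh,\ c-\gamma_H\rho_Gh\big).$$
Hence $q$ is the composite of the two homomorphisms
$$E\to C_G\oplus C_H,\quad(h,c)\mapsto(\gamma_Gh,\ c-\gamma_H\rho_Gh),$$
$$C_G\oplus C_H\to E/A^1,\quad(x,y)\mapsto q(\beta_Hx,y).$$
Since $q$ has a section, so does the second map. Thus $E/A^1$ is isomorphic to a summand of the tree group $C_G\oplus C_H$. ∎

**Lemma 7.2.** *If $u\in S_\alpha$ and $\iota u\in E_{\alpha+}$, then $u\in S_{\alpha+}$.*

*Proof.* For $\alpha=\infty$ this is the injectivity of $\iota$. Let $\alpha$ be an ordinal. By (6.2) and Lemma 4.1,
$$u\in V(kH_\alpha),\qquad\gamma_Hu\in pT(H_\alpha,H_\alpha\cap L).$$
Lemma 4.3(1) gives $u\in H_\alpha V(kH_{\alpha+1})$. By (6.1) for the group $H_{\alpha+1}$, together with (6.2), we have $V(kH_{\alpha+1})=H_{\alpha+1}S_{\alpha+1}$.

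Hence $u=hv$ with $v\in S_{\alpha+1}$ and $h\in H\cap S=tH$. Both $\rho_H(u)$ and $\rho_H(v)$ lie in $(tH)_{\alpha+1}$, and so does $h=\rho_H(u)\rho_H(v)^{-1}$. Thus $u\in S_{\alpha+1}$. ∎

**Lemma 7.3.** *For every level $\alpha$, the spaces $U_\alpha(A^1)$ and $U_\alpha(A^2)$ have a common complement in $U_\alpha(E)$.*

*Proof.* We use the usual description of the socle inside the group algebra (compare [1]). Put
$$K=\{x\in R:x^p=0\},\qquad Q=K/KI .$$
Let $Q^\alpha$ and $Q^{\alpha+}$ be the images in $Q$ of $K\cap R_\alpha$ and $K\cap R_{\alpha+}$. These objects do not depend on the choice of group basis.

An element of $kG$ lies in $K$ exactly when its coefficients sum to zero on each coset of $G[p]$. Thus $K=I_0R$, where $I_0$ is the augmentation ideal of $k[G[p]]$. Since $R$ is free over $k[G[p]]$,
$$Q\cong I_0/I_0^2\cong k\otimes_{\mathbb F_p}G[p],$$
with the class of $g-1$ corresponding to $1\otimes g$.

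Likewise, $K\cap R_\alpha$ is the ideal of $kG_\alpha$ generated by the elements $g-1$ with $g\in G_\alpha[p]$. So $Q^\alpha$ corresponds to $k\otimes G_\alpha[p]$, and similarly for $\alpha+$. The same holds for $H$. Therefore $g\mapsto g-1$ and $h\mapsto h-1$ induce isomorphisms
$$k\otimes U_\alpha(tG)\ \cong\ Q^\alpha/Q^{\alpha+}\ \cong\ k\otimes U_\alpha(tH).\tag{7.1}$$

The map $\iota$ identifies $U_\alpha(tG)$ with $U_\alpha(A^1)$ and $U_\alpha(tH)$ with $U_\alpha(A^2)$. Let $Y_G\le U_\alpha(tG)$ and $Y_H\le U_\alpha(tH)$ correspond to $U_\alpha(A^1)\cap U_\alpha(A^2)$.

Suppose that $g\in G_\alpha[p]$ and $h\in H_\alpha[p]$ have the same image in $U_\alpha(E)$. By Lemma 7.2, $u=gh^{-1}$ lies in $S_{\alpha+}$, so $u-1\in K\cap R_{\alpha+}$. Moreover,
$$(g-1)-(h-1)=(u-1)h\equiv u-1\pmod{KI}.$$
Hence $Y_G$ and $Y_H$ have the same image in $Q^\alpha/Q^{\alpha+}$.

By (7.1), the codimension of the $k$-span of this image equals both $\dim_{\mathbb F_p}U_\alpha(tG)/Y_G$ and $\dim_{\mathbb F_p}U_\alpha(tH)/Y_H$. So (3.1) holds. ∎

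**Completion of the proof.** By Theorem 3.1, $A^1$ and $A^2$ have a common complement $D$ in $E$. Put $D'=\iota^{-1}(D)$. Since $\iota$ is injective and its image contains both $A^j$,
$$S=tG\times D'=tH\times D'.$$
By (6.1), it follows that
$$V(kG)=G\times D'=H\times D'.$$

Now let $\Lambda$ be any commutative ring in which $p$ is not a unit. It has a homomorphism to an algebraically closed field $k$ of characteristic $p$. The induced map $V(\Lambda G)\to V(kG)$ sends each group basis isomorphically onto a group basis. In particular, every group basis of $\Lambda G$ is $p$-mixed. Given two of them, their images have a common complement in $V(kG)$, and its preimage is a common complement in $V(\Lambda G)$. Taking both bases equal to $G$ gives Theorem B.

Finally, let $\varphi:\Lambda H\to\Lambda G$ be an algebra isomorphism, where $H$ is any group. Then
$$h\mapsto\operatorname{aug}(\varphi h)^{-1}\varphi h$$
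maps $H$ isomorphically onto a group basis of $\Lambda G$. Two subgroups with a common complement are isomorphic, so $H\cong G$. This proves Theorem A. ∎

## 8. Proof of Corollary D

The reduction is standard (compare [12]). Put $P=G_{p'}$, so that $G/P$ is $p$-mixed. The algebra $kP$ is the algebra of locally constant $k$-valued functions on the profinite group $\widehat P=\operatorname{Hom}(P,k^\times)$.

The group $(kP)^\times$ is therefore divisible, and the inclusion $P\to(kP)^\times$ extends to a homomorphism $\psi:G\to(kP)^\times$. The map $g\mapsto g\psi(g)^{-1}$ factors through $G/P$, and its image is a $kP$-basis of $kG$. Hence
$$kG\cong kP\otimes_kk[G/P].\tag{8.1}$$

An infinite profinite group of weight $\kappa$ is homeomorphic to $\{0,1\}^\kappa$ [8, Theorem 9.15]. If $P$ is infinite, $\widehat P$ has weight $|P|$. If $P$ is finite, $\widehat P$ has $|P|$ points. So $kP$ depends only on $|P|$, and (8.1) shows that the stated conditions are sufficient.

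Conversely, $k[G/P]$ has no nontrivial idempotents, because it is a domain modulo its nilradical. By (8.1), $kP$ is the $k$-span of the idempotents of $kG$. Thus $kG$ determines $|P|$.

The quotient of $kG$ by the ideal generated by any maximal ideal of this subalgebra is isomorphic to $k[G/P]$. So $kG$ determines $k[G/P]$, which determines $G/P$ by Theorem A. ∎

## References

General background on group rings can be found in [19].

1. D. Beers, F. Richman, E. A. Walker, *Group algebras of abelian groups*, Rend. Sem. Mat. Univ. Padova 69 (1983), 41–50.
2. S. D. Berman, *Group algebras of countable abelian p-groups*, Publ. Math. Debrecen 14 (1967), 365–405.
3. P. Crawley, A. W. Hales, *The structure of abelian p-groups given by certain presentations*, J. Algebra 12 (1969), 10–23.
4. P. Danchev, *Commutative group algebras of abelian groups with uncountable powers and lengths*, Math. J. Okayama Univ. 51 (2009), 179–192.
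5. W. E. Deskins, *Finite Abelian groups with isomorphic group algebras*, Duke Math. J. 23 (1956), 35–40.
6. R. Göbel, W. May, *Cancellation of direct sums of countable abelian p-groups*, Proc. Amer. Math. Soc. 131 (2003), 2705–2710.
7. R. Göbel, W. May, *Modular group algebras of $\aleph_1$-separable p-groups*, Proc. Amer. Math. Soc. 131 (2003), 2987–2992.
8. E. Hewitt, K. A. Ross, *Abstract Harmonic Analysis I*, Springer, 1963.
9. P. Hill, W. Ullery, *A note on a theorem of May concerning commutative group algebras*, Proc. Amer. Math. Soc. 110 (1990), 59–63.
10. T. Kania, Z. Kostana, *Discrete subgroups of normed spaces are free*, arXiv:2408.03226.
11. L. Margolis, *The Modular Isomorphism Problem: a survey*, arXiv:2202.11412.
12. W. May, *Invariants for commutative group algebras*, Illinois J. Math. 15 (1971).
13. W. May, *Modular group algebras of totally projective p-primary groups*, Proc. Amer. Math. Soc. 76 (1979), 31–34.
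14. W. May, *Modular group algebras of simply presented abelian groups*, Proc. Amer. Math. Soc. 104 (1988), 403–409.
15. W. May, *The direct factor problem for modular abelian group algebras*, Contemp. Math. 93 (1989), 303–308.
16. W. May, *Joint complements and isomorphism of modular abelian group algebras*, J. Algebra Appl. 12 (2013).
17. W. May, *The isomorphism problem for modular abelian p-group algebras*, J. Algebra Appl. 13 (2014).
18. R. Oliver, *Whitehead Groups of Finite Groups*, Cambridge University Press, 1988.
19. D. S. Passman, *The Algebraic Structure of Group Rings*, Wiley, 1977.
20. J. Steprāns, *A characterization of free abelian groups*, Proc. Amer. Math. Soc. 93 (1985), 347–349.
21. M. J. Taylor, *Classgroups of Group Rings*, Cambridge University Press, 1984.
22. W. Ullery, *An isomorphism theorem for commutative modular group algebras*, Proc. Amer. Math. Soc. 110 (1990), 287–292.
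23. W. Ullery, *A direct factor theorem for commutative group algebras*, Comment. Math. Univ. Carolin. 33 (1992), 383–387.
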